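\documentclass{article}
\usepackage{amsfonts,amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\qed}{\hfill$\blacksquare$\par\medskip}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\AH}{AH}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title{The 2-adic spectral halo for Siegel modular forms of genus two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Abstract}

Let $\kappa$ be a character of $\Z_2^\times$ such that $w=\kappa(5)-1$ has valuation strictly between $0$ and $1$. We determine all the slopes of $U_2$ on overconvergent Siegel modular forms of genus~$2$, tame level~$1$ and scalar weight~$\kappa$. They are the numbers $(a+2b+3c)\,v(w)$ if $\kappa$ is even, and $(6+a+2b+3c)\,v(w)$ if $\kappa$ is odd, where $a,b,c$ run over the non-negative integers.

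It follows that the analogue of Coleman's halo conjecture holds for these forms: over the boundary of weight space, their spectral curve is a disjoint union of finite flat covers, on each of which the slope is a fixed multiple of~$v(w)$.

\section{Introduction}

\begin{definition}
Let $K$ be a finite extension of $\Q_2$, with valuation $v$ such that $v(2)=1$. A \emph{weight} is a continuous character $\kappa:\Z_2^\times\to K^\times$. It is \emph{even} or \emph{odd} according to the sign of $\kappa(-1)$, and its \emph{coordinate} is $w=\kappa(5)-1$. The operator $U=U_2$ acts on Fourier expansions of Siegel modular forms by
\[
U\Big(\sum_T a(T)q^T\Big)=\sum_T a(2T)q^T.
\]
Its \emph{slopes} are the valuations of its non-zero eigenvalues, counted with multiplicity.
\end{definition}

Coleman's halo conjecture for elliptic modular forms says that, near the boundary of weight space, the slopes are $v(w)$ times a fixed sequence. The same question arises for every eigenvariety, but the known proofs are tied to groups whose local factors have semisimple rank one. We answer it for scalar Siegel modular forms of genus~$2$ and tame level~$1$, at the prime~$2$.

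\begin{theorem}
\label{main}
Let $\kappa$ be a weight with $0<v(w)<1$. Every slope of $U$ on the overconvergent Siegel modular forms of genus~$2$, tame level~$1$ and weight~$\kappa$ is $n\cdot v(w)$ for an integer $n$. The multiplicity $d_n$ of this slope is given by
\[
\sum_{n\ge0}d_nt^n=\frac{Q(t)}{(1-t)(1-t^2)(1-t^3)},
\]
where $Q=1$ if $\kappa$ is even and $Q=t^6$ if $\kappa$ is odd. For the cusp forms of even weight $\kappa$, the same holds with $Q=t^2+t^3-t^5$.
\end{theorem}

All forms of odd weight are cuspidal. In even weight, the cuspidal slopes are $v(w)$ times
\[
2,\ 3,\ 3,\ 4,\ 4,\ 4,\ 5,\ 5,\ 5,\ 5,\ldots.
\]

In each of the three cases of the theorem, the series $\det(1-XU)$ are specialisations of one series over $\Z_2[[w]]$. Its zero locus is the \emph{spectral curve}.

\begin{corollary}
\label{halo}
Over the annulus $0<v(w)<1$, the spectral curve is a disjoint union of spaces $C_n$, where $C_n$ is finite and flat of degree $d_n$ over the annulus and has slope $n\cdot v(w)$. No irreducible component of the cuspidal spectral curve is finite over weight space.
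\end{corollary}

\begin{corollary}
\label{classical}
Let $\chi$ be a primitive Dirichlet character of conductor $2^r\ge16$. In every weight~$k$, the slopes of $U$ on the classical Siegel modular forms of genus~$2$, level $\Gamma_0(2^r)$ and character $\chi$ are integer multiples of $2^{3-r}$. The slope $2^{3-r}n$ occurs at most $d_n$ times, where the parity is that of $(-1)^k\chi(-1)$.
\end{corollary}

We do not treat vector weights, other tame levels or odd primes.

\section{Previous work}

In genus one, Kilford~\cite{kilford} found all the $2$-adic slopes at the boundary weights of conductor $4$ and $8$. He used a coordinate whose odd powers are killed by $U$, and reduced the problem to determinants over $\F_2$. We use both of these devices, in three variables. The whole boundary was then described by Buzzard and Kilford.

\begin{theorem}[Buzzard--Kilford~\cite{bk}]
\label{bk}
If $\kappa$ is even and $0<v(w)<3$, the slopes of $U_2$ on overconvergent elliptic modular forms of tame level~$1$ and weight $\kappa$ are $0,v(w),2v(w),\ldots$, each with multiplicity one.
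\end{theorem}

This accounts for the non-cuspidal slopes in Theorem~\ref{main}. It also predicts cuspidal slopes $2v(w),4v(w),\ldots$, coming from Saito--Kurokawa lifts. These are $O(n)$ of the roughly $n^3/36$ slopes up to $n\cdot v(w)$.

Roe~\cite{roe} proved the $3$-adic analogue of Theorem~\ref{bk}. Liu, Wan and Xiao~\cite{lwx} proved the halo conjecture for definite quaternion algebras over $\Q$, and Diao and Yao~\cite{dy} treated modular curves. For Hilbert modular forms there are computations and conjectures of Birkbeck~\cite{birkbeck}, and a theorem of Ren and Zhao~\cite{rz} at totally split primes.

In higher rank, Andreatta, Iovita and Pilloni~\cite{aip} constructed families of Siegel cusp forms. Johansson and Newton~\cite{jn}, following~\cite{halo}, extended eigenvarieties to the boundary of weight space. The closest result to ours is that of Ye~\cite{ye}, who bounded the Newton polygon of $U_p$ near the boundary from above and below for definite unitary groups of any rank. These bounds do not give the individual slopes. We know of no earlier determination of all the slopes of overconvergent Siegel modular forms of genus~$2$ in any weight.

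Our proof borrows several other ideas. The passage from central weights to all weights in Theorem~\ref{bound} is from~\cite{bk}, and the deduction of the halo from Theorem~\ref{det} follows~\cite{lwx}. Mestre~\cite{mestre} used the duplication formulae for theta constants as a $2$-adic Frobenius lift. The use of the Artin--Hasse exponential goes back to Dwork~\cite{dwork}, and we use it over weight space as in Davis, Wan and Xiao~\cite{dwx}.

\section{Overconvergent Siegel modular forms}

Let $L$ be the lattice of half-integral symmetric $2\times2$ matrices, and let $L'$ be the lattice of integral ones, so that $2L\subset L'\subset L$. We write $q^T=\exp(2\pi i\operatorname{tr}T\tau)$, and we let $\varphi$ be the map $F(\tau)\mapsto F(2\tau)$. On Fourier series over $\Z_2$ it is a lift of Frobenius.

The Siegel Eisenstein series $E_4$ is congruent to $1$ modulo $16$, and lifts the fourth power of the Hasse invariant. Let $M_k(\Z_2)$ be the module of level one forms of weight $k$ with Fourier coefficients in $\Z_2$. The ring
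\[
B=\bigcup_n E_4^{-n}M_{4n}(\Z_2)
\]
is finitely generated~\cite{igusa79}, and Fourier expansion is injective on $B/2B$. We write $\OO$ and $\OO^\dagger$ for its $2$-adic completion and its weak completion, tensored with~$K$. These are the rings of functions and of overconvergent functions on the ordinary locus $Z$ of the Satake compactification.

Let $\V$ be the ring of integral functions on the Igusa tower over $Z$ with group $\Z_2^\times$. We use the following standard facts~\cite{fc},~\cite[Chapter~8]{hida}. The ring $\V$ is $2$-adically complete. Fourier expansion is injective on $\V$ and on $\V/2\V$. The subspace of $\V\otimes K$ on which $a\in\Z_2^\times$ acts by $a^k$ is $H^0(Z,\omega^k)$.

\begin{definition}
\label{oc}
A \emph{$2$-adic form of weight $\kappa$} is an element $F$ of $\V\otimes K$ on which $\Z_2^\times$ acts by $\kappa$. For large $N$ we have $\kappa(a)^{2^N}=(a^4)^s$ with $s\in\OO_K$. We call $F$ \emph{overconvergent} if $F^{2^N}E_4^{-s}\in\OO^\dagger$ for some such $N$. We write $\M_\kappa$ for the set of overconvergent forms of weight $\kappa$.
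\end{definition}

We will see that $Z$ is a closed polydisc, so the next theorem applies to it.

\begin{theorem}[Bosch--Dwork--Robba~\cite{bdr}]
\label{bdr}
An element of a Tate algebra over $K$ which is algebraic over the subring of overconvergent series is overconvergent.
\end{theorem}

In particular, a section over $Z$ of a line bundle defined near $Z$ overconverges as soon as one of its powers does. So Definition~\ref{oc} agrees with the definition by the sheaves $\omega^\kappa$ of~\cite{aip,bp}.

We now construct coordinates on $Z$. Label the elements of $\F_2^2$ as $0,1,2,3$, with $1=(1,0)$, $2=(0,1)$ and $3=(1,1)$, and put
\[
f_a=\sum_{n\in\Z^2,\ n\equiv a\ (2)}q^{nn^t},\qquad g_a(\tau)=f_a(\tau/2)^2,\qquad A=(f_0+f_1+f_2+f_3)^2.
\]
The substitution $(n,n')\mapsto(\frac{n+n'}2,\frac{n-n'}2)$ gives $g_a=\sum_bf_bf_{a+b}$, so $A=\sum_a g_a$. Since $f_0(\tau/4)=\sum_af_a(\tau)$, we also have $\varphi A=g_0$. For $i=1,2,3$ we define
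\[
x_i=\frac{f_i}{2f_0},\qquad u_i=\frac{g_i}{4g_0}.
\]
These have integral Fourier expansions supported on $L'$. For $\{i,j,k\}=\{1,2,3\}$ they satisfy
\begin{equation}
\label{dup}
u_i=\frac{x_i+2x_jx_k}{1+4(x_1^2+x_2^2+x_3^2)},\qquad \varphi u_i=x_i^2,\qquad \frac{A}{\varphi A}=1+4(u_1+u_2+u_3).
\end{equation}
In the usual Fourier variables, the terms of least trace in $x_1,x_2,x_3$ are $q_1$, $q_2$ and $q_1q_2(\zeta^2+\zeta^{-2})$. These are algebraically independent modulo~$2$. So we may identify power series in the $x_i$ with their Fourier expansions, and this preserves the supremum norm of the coefficients.

By~\eqref{dup}, the $2u_i$ are integral power series in the $2x_i$ with linear part the identity. Hence, both in the expression for $u$ in terms of $x$ and in its inverse,
\begin{equation}
\label{div}
\text{the coefficients of degree $d$ are divisible by }2^{d-1}.
\end{equation}
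In particular $\Z_2\langle u\rangle=\Z_2\langle x\rangle$, and $\varphi$ is a Frobenius lift on this ring. Put $\A=K\langle u_1,u_2,u_3\rangle$, and let $\A^\dagger$ be the subring of overconvergent series. For $0\le r\le1$ put
\[
v_r\Big(\sum_m a_mu^m\Big)=\inf_m\big(v(a_m)-r|m|\big),\qquad |m|=m_1+m_2+m_3.
\]
By~\eqref{div}, we get the same value if we expand in $x$ instead of $u$.

Let $W\cong S_4$ be the group generated by the permutations of the $u_i$ and the changes of an even number of signs. It acts on the $x_i$ in the same way. Its ring of invariants in $\Z[u]$ is the polynomial ring on
\[
e_2=\sum u_i^2,\qquad e_3=u_1u_2u_3,\qquad e_4=\sum_{i<j}u_i^2u_j^2.
\]
We reserve the words \emph{symmetric} and \emph{antisymmetric} for the action of $S_3$.

\begin{theorem}
\label{coords}
The map $\varphi$ identifies $\OO$ with $\A^W$ and $\OO^\dagger$ with $(\A^\dagger)^W$. Moreover $A/E_4^{1/4}$ is a unit of $\OO^\dagger$.
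\end{theorem}

A level one form $F$ of even weight $k$ is a homogeneous polynomial of degree $2k$ in the second order theta constants $\Theta_a=f_a(\tau/4)$; see~\cite{igusa64,runge}. The translation $\tau\mapsto\tau+S$ multiplies $\Theta_a$ by $i^{a^tSa}$. So in each monomial which occurs, the exponents of $\Theta_1,\Theta_2,\Theta_3$ are even and congruent modulo~$4$. The group $\mathrm{GL}_2(\Z)$ permutes these three constants. Hence $\varphi F=g_0^kP_F(u)$ for a $W$-invariant polynomial $P_F$. Fourier expansions show that $P_{E_4}\equiv1\pmod2$. Thus $\varphi$ embeds $\OO$ isometrically in $\A^W$, and sends $\OO^\dagger$ into $(\A^\dagger)^W$.

For surjectivity it is enough to show that $e_2,e_3,e_4\in\varphi\OO^\dagger$. The ten even theta constants satisfy
\[
\theta_{a,b}^2=\sum_c(-1)^{b\cdot c}\Theta_c\Theta_{a+c},
\]
and their eighth powers are permuted by $\mathrm{Sp}_4(\Z)$ in weight~$4$. So the polynomial $\prod(Y-\theta_{a,b}^8/E_4)$ has coefficients in $B$, and it is congruent to $Y^6(Y-1)^4$ modulo~$2$. The weak completion of $B$ is Henselian along $(2)$, by~\cite{etesse}. By uniqueness of Hensel factorisations, the factor $\prod_b(Y-\theta_{0,b}^8/E_4)$ therefore has coefficients in $\OO^\dagger$.

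Write $\theta_{0,b}^8/E_4=1+16y_b$. The $y_b$ have integral Fourier expansions, so their elementary symmetric functions are integral elements of $\OO^\dagger$. The series $(1+16y)^{1/4}$ lies in $\Z_2[[2y]]$. It follows that every symmetric polynomial in the four functions $\theta_{0,b}^2/E_4^{1/4}$ lies in $\OO^\dagger$. Their mean is $A/E_4^{1/4}$, which is $1$ modulo $2$ and hence a unit. So $\OO^\dagger$ contains the symmetric polynomials in the $\theta_{0,b}^2/A$. Finally
\[
\varphi(\theta_{0,b}^2/A)=1+4(\pm u_1\pm u_2\pm u_3),
\]
with an even number of minus signs. The group $W$ acts as the full symmetric group on these four expressions, so their symmetric polynomials make up $K[u]^W$.\qed

If $f\in\A$ is symmetric, then $\varphi f=f(x_1^2,x_2^2,x_3^2)$ is $W$-invariant. So $f$ itself lies in $\OO$, and it lies in $\OO^\dagger$ if $f\in\A^\dagger$.

Odd weights are handled by a Jacobian. Let $J(y)$ be the Jacobian determinant of $y_1,y_2,y_3$ with respect to the three derivations which multiply $q^T$ by $T_{11}$, $T_{12}$ and $T_{22}$. Put $J=J(u)$ and $D=\det(\partial u_i/\partial x_j)$, so that $J=D\cdot J(x)$. By~\eqref{div}, $v_1(D)\ge0$ and $D\equiv1\pmod 2$.

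Forms of weight $3$ are invariant holomorphic $3$-forms, so $\omega^3$ is the canonical sheaf on the smooth locus of the Satake compactification. By Theorem~\ref{coords}, it is generated near $Z$ by the Jacobian $J_0$ of the coordinates $\varphi^{-1}e_i$. Up to a non-zero constant,
\begin{equation}
\label{jac}
\varphi J_0=J\cdot\prod_{i<j}(u_i^2-u_j^2).
\end{equation}

It is easier to compute with the operator
\[
U'\Big(\sum_{T\in L'}a(T)q^T\Big)=\sum_{T\in L'}a(2T)q^T
\]
than with $U$. For $\eps\in\{0,1\}$, let $\psi_\eps$ be the operator on $\A$ which sends $x^{2m+(\eps,\eps,\eps)}$ to $u^m$ and kills all other monomials in $x$. It satisfies $\psi_\eps(f\cdot\varphi y)=y\,\psi_\eps(f)$.

\begin{lemma}
\label{U}
For $f\in\A$ we have $U'(J^\eps f)=J^\eps\psi_\eps(D^\eps f)$.
\end{lemma}

The three matrices $aa^t$ with $a\ne0$ form a basis of $L'/2L'$, and $x_a$ is supported on the class of $aa^t$. So $U'$ kills $x^m$ unless every $m_i$ is even, and $U'(x^{2m})=U'(\varphi u^m)=u^m$. Similarly, $J(x)$ is supported on the same class as $x_1x_2x_3$, so $U'$ kills $J(x)x^m$ unless every $m_i$ is odd. Computing $J(\varphi u)$ in two ways gives $8\varphi J=8x_1x_2x_3J(x)$. Hence $J(x)x^{2m+(1,1,1)}=\varphi(Ju^m)$, which $U'$ sends to $Ju^m$.\qed

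Next we construct a family of invertible forms over the even weights. Put $\Lambda=\Z_2[[w]]$ and $\m=(2,w)$. Let $R$ be $\Lambda$ or $\OO_K$, let $I$ be its maximal ideal, and let $R\langle u\rangle$ be the $I$-adic completion of $R[u]$.

\begin{definition}
A \emph{multiplier} is an element $\mu\in R\langle u\rangle$ with $\mu(0)=1$ and $\mu\equiv1\pmod I$. Two multipliers are \emph{equivalent} if their ratio is $y/\varphi y$ for a multiplier~$y$.
\end{definition}

\begin{lemma}
\label{fixed}
Let $\mu$ be a multiplier.
\begin{enumerate}
\item There is a unique $g\in R\langle u\rangle$ with $g(0)=1$ and $\psi_0(\mu g)=g$. It is a multiplier, and it is symmetric if $\mu$ is.
\item The multiplier $\mu^\natural=\mu g/\varphi g$ depends only on the equivalence class of $\mu$.
\item If $R=\OO_K$ and $v_r(\mu)\ge0$ for some $0<r\le1$, then $v_r(g)\ge0$ and $v_r(\mu^\natural)\ge0$.
\end{enumerate}
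\end{lemma}

The operator $Hf=\psi_0(\mu f)$ preserves constant terms. Modulo $I$ it sends $u^{2m}$ to $u^m$ and kills the other monomials. By linearity and induction on powers of $I$, it follows that $H^nf\to0$ whenever $f(0)=0$. So $g=\lim H^n(1)$ exists and is the only solution. This gives (1). Replacing $\mu$ by $\mu y/\varphi y$ replaces $g$ by $g/y$, which gives (2).

For (3), note that $\varphi\psi_0f$ is the part of $f$ which is even in each $x_i$. So neither $\psi_0$ nor $\varphi\psi_0$ decreases $v_r$. Hence $v_r(g)\ge0$, and $v_r(\varphi g)=v_r(\varphi\psi_0(\mu g))\ge0$. The series with constant term $1$ and $v_r\ge0$ form a group, so $v_r(\mu^\natural)\ge0$.\qed

Let $\AH(t)=\exp(\sum_{n\ge0}t^{2^n}/2^n)\in\Z_2[[t]]$ be the Artin--Hasse series, and define $\pi=w+\cdots\in\Lambda$ by $\AH(\pi)=1+w$. Put
\[
\ell=\frac{\log A}{\log5},\qquad h=\ell-\varphi\ell=\frac{\log(1+4(u_1+u_2+u_3))}{\log5},
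\]
\[
\E^0=\exp\Big(\sum_{n\ge0}\frac{\pi^{2^n}}{2^n}\varphi^n\ell\Big),\qquad
M^0=\frac{\E^0}{\varphi\E^0}=\exp\Big(\sum_{n\ge0}\frac{\pi^{2^n}}{2^n}\varphi^nh\Big).
\]
Here $\varphi$ acts trivially on $\Lambda$. Both $\ell$ and $h$ are integral, and $v_1(h)\ge-1$. By the Dieudonn\'e--Dwork lemma, $\E^0$ and $M^0$ are integral power series in $\pi$. So $M^0$ is a symmetric multiplier over $\Lambda$.

By Theorem~\ref{coords}, $\ell$ lies in $\V$; the element $-1\in\Z_2^\times$ fixes it, and $5$ sends it to $\ell+1$. The same is true of $\varphi^n\ell$, which differs from $\ell$ by an integral element of $\OO$. Hence $\E^0\in\V[[w]]$, and $-1$ fixes $\E^0$ while $5$ multiplies it by $\AH(\pi)=1+w$.

Let $g$ be given by Lemma~\ref{fixed} for $M^0$, and put
\[
\E=\E^0g,\qquad M=\E/\varphi\E=(M^0)^\natural.
\]
For every even $\kappa$, the specialisation $\E_\kappa$ is an invertible $2$-adic form of weight $\kappa$, supported on $L'$.

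\begin{theorem}
\label{bound}
The coefficient of $u^m$ in $M$ lies in $\m^{|m|}$. The same holds for the coefficient of $x^m$.
\end{theorem}

We will show that $v_1(M_\kappa)\ge0$ whenever $v(w)>1$. This is enough. Indeed, if $\sum_ib_iw^i$ is the coefficient in question, then Cauchy's inequalities give $v(b_i)+i(1+\eta)\ge|m|$ for all rational $\eta>0$, and so $v(b_i)+i\ge|m|$.

So we specialise $w$ to an element with $v(w)=1+\eta>1$. Then $\pi$ and $\lambda=\log(1+w)=\sum\pi^{2^n}/2^n$ also have valuation $1+\eta$. Let $\mathcal N$ be the set of $f\in\A$ with $f(0)=0$ and $v_0(f)>1$. The exponential sends $\mathcal N$ to multipliers, and elements which are congruent modulo $(1-\varphi)\mathcal N$ give equivalent multipliers. Each $\pi^{2^n}/2^n$ has valuation greater than~$1$, so $M^0_\kappa$ is equivalent to $\exp(\lambda h)$. We have $v_1(\lambda h)\ge\eta$.

Suppose that $G=\sum_{m\ne0}a_mx^m$ has $v_1(G)\ge\delta>0$; in particular $G\in\mathcal N$. Put
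\[
\mu_G=\prod_m\AH(a_mx^m),\qquad G^*=-\sum_m\sum_{j\ge1}\frac{a_m^{2^j}}{2^j}\,u^{2^{j-1}m}.
\]
Then $v_1(\mu_G-1)\ge\delta$. Also $v_1(G^*)\ge2\delta$, because
\[
2^j(|m|+\delta)-j-2^{j-1}|m|\ \ge\ 2^{j-1}-j+2^j\delta\ \ge\ 2\delta.
\]
As $\varphi u_i=x_i^2$, we have $\log\mu_G=G-\varphi G^*$, that is,
\[
G=\log\mu_G+G^*-(1-\varphi)G^*.
\]
Apply this to $G_0=\lambda h$ and to $G_{n+1}=G_n^*$, and sum over $n$. Since $v_1(G_n)\ge2^n\eta$, everything converges. We find that $\exp(\lambda h)$ is equivalent to $\mu=\prod_n\mu_{G_n}$, and $v_1(\mu)\ge0$. By Lemma~\ref{fixed}, $M_\kappa=\mu^\natural$ has $v_1(M_\kappa)\ge0$.\qed

We can now write down the matrix of $U$. Define
\[
P_\eps(f)=\psi_\eps(D^\eps Mf).
\]
By Theorem~\ref{bound} and~\eqref{div},
\begin{equation}
\label{entries}
\text{the coefficient of $u^i$ in $P_\eps(u^j)$ lies in }\m^{\max(0,\ 2|i|+3\eps-|j|)}.
\end{equation}
For $0<r<\min(1,v(w))$, let $\A_r$ be the Banach algebra of functions on the polydisc $|u_i|\le2^r$. By~\eqref{entries}, after specialising $w$ and rescaling the monomials to have norm one, the entries in row $i$ have valuation at least $r|i|$. So $P_\eps$ is compact on $\A_r$.

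\begin{lemma}
\label{model}
Write $\kappa(a)=\kappa'(a)a^{3\eps}$ with $\kappa'$ even and $\eps\in\{0,1\}$. Then $\M_\kappa=\E_{\kappa'}J_0^\eps\OO^\dagger$. The characteristic series of $U$ on $\M_\kappa$ is that of $P_\eps$, specialised at $\kappa'$, on the symmetric functions if $\eps=0$ and on the antisymmetric functions if $\eps=1$. For $\eps=0$, the cusp forms correspond to the symmetric functions which vanish on the coordinate axes.
\end{lemma}

We write $\E$ and $M$ for their specialisations at $\kappa'$. For $N$ large and $s=2^N\log\kappa'(5)/\log5$, the series
\[
y=\E^{2^N}A^{-s}=g^{2^N}\exp\Big(2^N\sum_n\frac{\pi^{2^n}}{2^n}(\varphi^n\ell-\ell)\Big)
\]
is a symmetric multiplier. The multiplier $\mu=\varphi y/y=M^{-2^N}(1+4\sum u_i)^s$ is overconvergent, so $v_r(\mu)\ge0$ for some $r>0$. As $\psi_0(\mu y)=y$, Lemma~\ref{fixed} shows that $y\in\A^\dagger$. By Theorem~\ref{coords}, $\E$ is therefore overconvergent. Every $2$-adic form of weight $\kappa$ is $\E J_0^\eps f$ with $f\in\OO$, and by Theorem~\ref{bdr} it is overconvergent exactly when $f\in\OO^\dagger$.

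For small $r$, let $N_r$ be the space of series $\E J^\eps f$, with $f\in\A_r$ symmetric or antisymmetric according to $\eps$. Since $\E=M\cdot\varphi\E$, Lemma~\ref{U} gives
\[
U'(\E J^\eps f)=\E J^\eps P_\eps(f).
\]
As $M$ is a symmetric unit of $\A_r$, we may replace $\E$ by $\varphi\E$ in the definition of $N_r$.

Let $\pr$ be the projection which keeps the Fourier coefficients indexed by $2L$. The series $u_1,u_2,u_3$ are supported on the three non-zero classes of $L'/2L$, and $\varphi\E$ and $J$ are supported on $2L$. So $\pr$ acts on $\varphi\E\cdot J^\eps f$ by averaging $f$ over the even sign changes. The product in~\eqref{jac} generates the $W$-anti-invariants over the $W$-invariants. Hence, by Theorem~\ref{coords}, $\varphi\M_\kappa$ is the union of the spaces $\pr N_r$.

On Fourier expansions we have $\varphi U=\pr U'\varphi$ and $U'\pr=U'$. Therefore
\[
\det(1-XU)=\det(1-X\pr U'\mid N_r)=\det(1-XU'\pr\mid N_r)=\det(1-XU'\mid N_r).
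\]
All these maps preserve the condition that the support consists of positive definite matrices. The Siegel $\Phi$ operator sets $u_2=u_3=0$, so for $\eps=0$ this condition says that $f$ vanishes on the axes.\qed

Let $\LL\subset\Z_2[u]$ be the lattice of symmetric polynomials, of antisymmetric polynomials, or of symmetric polynomials vanishing on the axes, with $\eps=0,1,0$ respectively. Each is graded and saturated, and has a basis of signed orbit sums of monomials. We give a basis element of degree $d$ the \emph{height} $d+3\eps$. Counting partitions into at most three parts shows that there are $d_n$ basis elements of height $n$, with $d_n$ as in Theorem~\ref{main}.

Let $\nu(N)$ be the sum of the $N$ smallest heights, and put $N(n)=d_0+\cdots+d_n$. By Serre~\cite[Proposition~7]{serre}, the coefficient $c_N$ of $X^N$ in the characteristic series is, up to sign, the sum of the principal $N\times N$ minors. By~\eqref{entries}, each such minor lies in $\m^e$, where $e$ is the sum of the heights of its rows. Hence the sum converges in $\Lambda$, and
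\begin{equation}
\label{hodge}
c_N\in\m^{\nu(N)}.
\end{equation}
The following theorem, proved in the next section, says that this bound is sharp.

\begin{theorem}
\label{det}
If $N=N(n)$ for some $n$, then the coefficient of $w^{\nu(N)}$ in $c_N$ is odd.
\end{theorem}

We deduce the results of the introduction. Suppose that $0<v(w)<1$. The coordinates of $\kappa$ and $\kappa'$ are congruent modulo $4$, so they have the same valuation. By~\eqref{hodge} we have $v(c_N)\ge\nu(N)v(w)$, and every term of $c_N$ other than the one in $w^{\nu(N)}$ has strictly larger valuation. So equality holds for $N=N(n)$. These are all the vertices of the convex polygon $N\mapsto\nu(N)v(w)$, which is therefore the Newton polygon. With Lemma~\ref{model}, this proves Theorem~\ref{main}.

The abscissae of the vertices do not depend on $w$. So over each closed subannulus the locus of slope $n\cdot v(w)$ is open and closed in the spectral curve, and is finite and flat of degree $d_n$; see~\cite[\S4]{buzzard} and~\cite{lwx}. These loci glue to give $C_n$. Suppose that a cuspidal component were finite over a weight disc. The norm of the $U$-eigenvalue would then be a nowhere vanishing function on the disc, and so would have constant valuation. But over the annulus its valuation is a positive multiple of $v(w)$. This proves Corollary~\ref{halo}.

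Finally, by overconvergence of the canonical subgroup~\cite{rabinoff}, the classical space in Corollary~\ref{classical} is a $U$-stable subspace of $\M_\kappa$, where $\kappa(a)=a^k\chi(a)$. Since $\chi(5)$ has order $2^{r-2}$, we have $v(w)=2^{3-r}<1$. This proves Corollary~\ref{classical}.\qed

\section{Determinants modulo 2}

To prove Theorem~\ref{det} we work modulo $2$. There $u_i=x_i$, and we call this variable~$t_i$. Also $D=1$, and $\varphi$ becomes the map $\sigma:t_i\mapsto t_i^2$, which fixes $w$. Multipliers are now elements of $1+w\F_2[t][[w]]$ which equal $1$ at $t=0$.

\begin{definition}
A multiplier $\mu$ modulo $2$ is \emph{admissible} if the coefficient of $t^m$ is divisible by $w^{|m|}$ for every $m$. Its \emph{leading part} is then the series $\mu^{\rm top}\in\F_2[[t]]$ obtained by putting $w=0$ in $\mu(t/w)$.
\end{definition}

The reduction of $M$ is admissible, by Theorem~\ref{bound}. We will replace it by an equivalent multiplier whose leading part separates the three variables.

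\begin{theorem}
\label{separate}
Modulo $2$, the multiplier $M$ is equivalent to an admissible multiplier $M^1$ with leading part $\AH(t_1)\AH(t_2)\AH(t_3)$.
\end{theorem}

It is enough to prove this for $M^0$. Let $\mathcal P$ be the $2$-adic completion of $\Z_2[t_1^{1/2^\infty},t_2^{1/2^\infty},t_3^{1/2^\infty}]$, on which $\sigma(t^m)=t^{2m}$ is an automorphism. Write $x=\xi(u)$ for the inverse of the substitution in~\eqref{dup}. Define triples in $\mathcal P$ by
\[
u^{(0)}=t,\qquad x^{(n)}=\xi(u^{(n)}),\qquad u_i^{(n+1)}=\sigma^{-1}\big(x_i^{(n)}\big)^2.
\]
All of them are congruent to $t$ modulo $2$. Squaring improves a congruence modulo $2^j$ to one modulo $2^{j+1}$, so the $u^{(n)}$ converge. Sending $u$ to the limit defines a homomorphism $\iota:\Z_2\langle u\rangle\to\mathcal P$ with $\iota\varphi=\sigma\iota$ and $\iota(u_i)\equiv t_i\pmod2$.

We estimate $\iota h$ through its derivatives. Put $\partial_l=t_l\,\partial/\partial t_l$. For $\alpha=1,2$, let $\mathcal C_\alpha$ be the set of elements of $\mathcal P$ in which the coefficient of $t^m$ has valuation at least $\alpha(|m|-1)$. Then $\mathcal C_2\subset\mathcal C_1$, and $2^{\alpha(d-1)}$ times a product of $d$ elements of $\mathcal C_\alpha$ lies in $\mathcal C_\alpha$. We claim that
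\[
u_i^{(n)}\in\mathcal C_2,\qquad\partial_lu_i^{(n)}\in\mathcal C_2,\qquad\partial_lu_i^{(n)}\equiv\delta_{il}t_i\pmod2.
\]
This is clear for $n=0$. If it holds for $n$, then~\eqref{div} shows that $x_i^{(n)}$ and $\partial_lx_i^{(n)}$ lie in $\mathcal C_1$, and that $\partial_lx_i^{(n)}\equiv\delta_{il}t_i$. Now
\[
\partial_lu_i^{(n+1)}=\sigma^{-1}\big(x_i^{(n)}\,\partial_lx_i^{(n)}\big),
\]
and $\sigma^{-1}$ sends a product of two elements of $\mathcal C_1$ into $\mathcal C_2$. The claim follows.

Put $S=\sum_iu_i^{(n)}$. Then
\[
\partial_l\,h(u^{(n)})=\frac4{\log5}\cdot\frac{\partial_lS}{1+4S}
\]
lies in $\mathcal C_2$ and is congruent to $t_l$ modulo $2$. Passing to the limit in each coefficient gives
\begin{equation}
\label{witt}
\iota h=t_1+t_2+t_3+\sum_{m\ne0}a_mt^m,\qquad v(m_la_m)\ge\max(1,\,2|m|-2)\ \text{ for all }l.
\end{equation}

Consider a term with $a_m\ne0$. Write $a_m=2^sb$ with $b\in\Z_2^\times$, and put $e=\min_lv(m_la_m)$. Then $2^sm=2^em'$, where $m'$ has integer entries. By~\eqref{witt} we have $e\ge1$ and $|m|\le1+e/2<2^e$. Therefore
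\begin{equation}
\label{strict}
|m'|<2^s.
\end{equation}

Since $\iota\varphi=\sigma\iota$, the definition of $M^0$ gives
\[
\iota M^0=\prod_i\AH(\pi t_i)\cdot\prod_m\AH(\pi t^m)^{a_m}.
\]
Modulo $2$, the factor indexed by $m$ is $\sigma^e(\mu_m)$, where
\[
\mu_m=\AH(\pi^{2^s}t^{m'})^b\in\F_2[t][[w]].
\]
Now $\sigma^e(\mu_m)/\mu_m=\sigma(y_m)/y_m$ with $y_m=\prod_{0\le j<e}\sigma^j(\mu_m)$. The products of the $\mu_m$ and of the $y_m$ converge $w$-adically, because $a_m\to0$. So $M^0$ is equivalent modulo $2$ to
\[
M^1=\prod_i\AH(\pi t_i)\cdot\prod_m\mu_m.
\]
By~\eqref{strict}, each $\mu_m$ is admissible with leading part $1$.\qed

The equivalence just constructed need not be overconvergent. The next lemma, which is an instance of an argument of Anderson~\cite{anderson}, shows that this does not matter.

\begin{lemma}
\label{gauge}
Let $\mu$ and $\mu'$ be equivalent admissible multipliers modulo $2$. Then the operators $Pf=\psi_\eps(\mu f)$ and $P'f=\psi_\eps(\mu'f)$, on the basis of all monomials, have the same characteristic series over $\F_2[[w]]$.
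\end{lemma}

We work modulo an arbitrary power of $w$, so that all multipliers are polynomials in $t$. Let $F_d$ be the module of polynomials of degree at most $d$. Both operators send $F_d$ into $F_{d/2+O(1)}$. So their characteristic series are their determinants on $F_d$, for any large $d$.

If $\mu'=\mu y/\sigma y$, then $P'=y^{-1}Py$. Let $c$ bound the degrees of $y$ and $y^{-1}$. Then $F_d\subset yF_{d+c}\subset F_{d+2c}$, and $P$ maps all three modules into the direct summand $F_d$ when $d$ is large. Hence
\[
\det(1-XP'\mid F_{d+c})=\det(1-XP\mid yF_{d+c})=\det(1-XP\mid F_d),
\]
as required.\qed

We are left with a determinant in one variable. Write $\AH(t)\equiv\sum_k\beta_kt^k\pmod2$, with $\beta_k=0$ for $k<0$.

\begin{lemma}
\label{onevar}
For $\eps\in\{0,1\}$ and every $n\ge0$, the matrix $(\beta_{2i+\eps-j})_{0\le i,j\le n}$ is invertible over $\F_2$.
\end{lemma}

For $\eps=0$, the top row is $(1,0,\ldots,0)$, and deleting the first row and column leaves the matrix for $\eps=1$. So we may assume that $\eps=0$. Let $f\ne0$ be a polynomial of degree at most $n$. We must show that the even part of $\AH\cdot f$ is not divisible by $t^{2n+2}$.

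In characteristic $2$ the even part of a series $G$ is $G+tG'$. Put $z=t\AH'/\AH=\sum_{j\ge0}t^{2^j}$, so that $t=z^2+z$. The even part of $\AH\cdot f$ is then
\[
\AH\cdot\big((f+tf')+zf\big).
\]
As polynomials in $z$, the term $f+tf'$ is zero or has even degree at most $2n$, while $zf$ has odd degree at most $2n+1$. Their sum is therefore a non-zero polynomial in $z$ of degree at most $2n+1$. Since $z$ is a uniformiser of $\F_2[[t]]$, the sum vanishes to order at most $2n+1$.\qed

We now prove Theorem~\ref{det}. For an admissible multiplier $\mu$, let $H_n(\mu)$ be the endomorphism of the space of polynomials of degree at most $n$ in $\F_2[t_1,t_2,t_3]$ which sends $f$ to $\psi_\eps(\mu^{\rm top}f)$, with the terms of degree greater than $n$ discarded.

Consider the matrix of $f\mapsto\psi_\eps(\mu f)$ on all monomials. Its $(i,j)$ entry is the coefficient of $t^{2i+(\eps,\eps,\eps)-j}$ in $\mu$. So its principal minor on a set $\Sigma$ of exponents is divisible by $w^{e(\Sigma)}$, where $e(\Sigma)=\sum_{i\in\Sigma}(|i|+3\eps)$. The set $\Sigma_n=\{i:|i|\le n\}$ is the only set of its size which minimises $e$. Hence $\det H_n(\mu)$ is the coefficient of $w^{e(\Sigma_n)}X^{\#\Sigma_n}$ in the characteristic series. By Theorem~\ref{separate} and Lemma~\ref{gauge},
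\[
\det H_n(M)=\det H_n(M^1).
\]

The matrix of $H_n(M^1)$ is the principal submatrix on $\Sigma_n$ of the tensor cube of $(\beta_{2i+\eps-j})_{i,j\ge0}$. By Lemma~\ref{onevar}, this last matrix is a product $T_-T_+$ of a lower and an upper unitriangular matrix over $\F_2$. The set $\Sigma_n$ is closed under lowering any coordinate. So the submatrix of $T_-^{\otimes3}T_+^{\otimes3}$ on $\Sigma_n$ is the product of the submatrices of $T_-^{\otimes3}$ and $T_+^{\otimes3}$, both of which have determinant $1$. Thus $H_n(M)$ is invertible for every $n$.

It remains to pass to the lattice $\LL$. It is graded and saturated, so $\LL/2\LL$ is a graded subspace of $\F_2[t]$. Let $f$ be a homogeneous element of this subspace, of degree at most $n$. For $d\le n$, the degree $d$ part of $H_n(M)f$ is the coefficient of $w^{2d+3\eps-\deg f}$ in the degree $d$ part of $P_\eps f$. Since $P_\eps$ preserves the closed $\Lambda$-span of $\LL$, this lies in $\LL/2\LL$. So $H_n(M)$ preserves the part of $\LL/2\LL$ of degree at most $n$, and its restriction to that subspace is invertible.

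This subspace has dimension $N=N(n+3\eps)$. By the same consideration of principal minors as above, the determinant of the restriction is the coefficient of $w^{\nu(N)}$ in $c_N$ modulo~$2$. The remaining values of $N(\cdot)$ are zero, and $c_0=1$. This proves Theorem~\ref{det}, and completes the proof of Theorem~\ref{main}.\qed

\end{document}
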